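\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Non-existence of some smooth hypersurfaces\\ and complete intersections over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} It is not known whether a projective hypersurface of positive dimension and of degree at least $3$ can be smooth over $\Z$. We exclude unconditionally the cubics of dimension at most $11$, the quartics of dimension at most $7$, and the quintics and sextics of dimension at most $5$. These are special cases of a theorem on complete intersections, which also excludes the intersections of two, three or four quadrics in every positive dimension. The proof combines the method of Fontaine and Abrashkin with the Lefschetz trace formula and with a sharper ramification bound for orthogonal Fontaine-Laffaille representations whose extreme weights have multiplicity one. The general question remains open.

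\tableofcontents

\section{Introduction}
Our purpose is to prove, without any hypothesis on $L$-functions, that certain complete intersections cannot be smooth over $\Z$. We begin with what is known about this problem.

Smooth quadrics over $\Z$ exist in every dimension, and the binary cubic $xy(x-y)$ defines a smooth scheme of relative dimension zero. No smooth hypersurface over $\Z$ of degree $d\geq3$ and relative dimension $m\geq1$ is known. Whether one exists is Question B in the recent article \cite{Ch} of G. Chenevier. Equivalently, one asks for an integral form of degree $d$ in $m+2$ variables whose discriminant is $\pm1$.

Plane curves are excluded by the theorem of J.-M. Fontaine \cite{Fo1} and V. Abrashkin that there is no non-zero abelian scheme over $\Z$. Later these authors proved in \cite{Fo2} and \cite{Ab} that the generic fibre of a smooth proper $\Z$-scheme satisfies
\begin{align}\label{FA}
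h^{i,j}=0\qquad\text{for}\quad i\neq j,\quad i+j\leq3.
\end{align}
Together with the folklore case of cubic surfaces (cf. \cite{Ch}), this settles the question for $m\leq3$. Under the generalized Riemann hypothesis, (\ref{FA}) extends to $i+j=4$. We refer to \cite{BMP} for a survey. In higher dimension, Chenevier assumes the Hasse-Weil conjecture for the hypersurface and deduces from the explicit formula that $(m+2)(d-2)/d>555$.

The range obtained here is far smaller than this conditional one, but nothing is assumed.

\begin{thm}\label{A}
There is no smooth hypersurface of degree $d$ in $\PP^{m+1}_\Z$, with $m\geq1$, in the following cases:
$$d=3,\ m\leq11;\qquad d=4,\ m\leq7;\qquad d\in\{5,6\},\ m\leq5.$$
\end{thm}

This is a special case of Theorem~\ref{main} on complete intersections. That theorem also excludes the intersections of two, three or four quadrics in every positive dimension, and those of five quadrics in every odd dimension.

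The invariant which governs the proof is the Hodge level of the middle cohomology, that is, the largest value of $|i-j|$ for which $h^{i,j}\neq0$. It can be much smaller than the dimension. When the level is $1$, $2$ or $3$, the method of Fontaine and Abrashkin applies after a Tate twist. In these cases our contribution is only to draw the consequence. Level $0$ is treated by counting points over $\F_2$. The cubic tenfolds, the quartic sixfolds and the sextic fourfolds have level $4$, and they require a further argument. Indeed, for level $4$ and $p=7$, the known ramification bound gives number fields of root discriminant less than $7^{5/3}\approx25.6$. This is above the limit $4\pi e^\gamma\approx22.38$ of the unconditional discriminant bounds.

We use the intersection form to get below this limit. In the three cases just mentioned, the extreme Hodge number is $1$. The matrix entry of an orthogonal similitude which joins the two extreme weights is then quadratic in the other entries. We show that the ramification is consequently bounded as if the level were $3$ (Theorem~\ref{ram}). This leads to case (ii) of the following statement. Throughout, the cyclotomic character has Hodge-Tate weight $1$.

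\begin{thm}\label{B}
Let $V$ be a finite-dimensional continuous $\Q_7$-representation of $G_\Q=\Gal(\overline\Q/\Q)$ which is unramified outside $7$ and crystalline at $7$. Suppose that one of the following conditions holds.

(i). The Hodge-Tate weights of $V$ lie in $[0,3]$.

(ii). The Hodge-Tate weights of $V$ lie in $[0,4]$, the weight $4$ has multiplicity one, and there is a non-degenerate symmetric equivariant pairing $V\times V\to\Q_7(4)$.

Then every irreducible constituent of $V$ is isomorphic to $\Q_7(a)$ for some integer $a$.
\end{thm}

Case (i) is essentially due to Fontaine \cite{Fo2}, and our global argument follows the pattern of his, including the choice of the prime $7$. The use of fields of norms to bound ramification goes back to Abrashkin. The Kummer tower which we use was introduced in this subject by C. Breuil \cite{Br}, and it was applied to ramification bounds by X. Caruso and T. Liu \cite{CL}. Measuring a Hodge cocharacter by its weights on the Lie algebra of the structure group is familiar in the deformation theory of Galois representations (cf. \cite{BL}).

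The text is organized in three further sections. Section 2 is local and contains the ramification bound. Section 3 is devoted to Theorem~\ref{B}. In Section 4, we state and prove the theorem on complete intersections.

\section{Ramification of orthogonal Fontaine-Laffaille representations}

\subsection{Fontaine-Laffaille modules}
Fix an odd prime $p$ and an integer $r$ with $0\leq r\leq p-2$. We write $G=\Gal(\overline\Q_p/\Q_p)$, and we denote by $G^v$ the ramification groups in the upper numbering of \cite{Se}. Thus $G^0$ is the inertia group.

\begin{defn}
A Fontaine-Laffaille module is a finite-dimensional $\F_p$-vector space $M$ with a decreasing filtration such that $\Fil^0M=M$ and $\Fil^{r+1}M=0$, together with a linear isomorphism $\varphi:\gr M\to M$. Its weights are the integers $i$, each counted $\dim\gr^iM$ times. Its dual $M^\vee$ is the dual space with the filtration $\Fil^iM^\vee=(\Fil^{r+1-i}M)^\perp$ and with the inverse transpose of $\varphi$.
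\end{defn}

Let $e_1,\ldots,e_n$ be a basis of $M$ adapted to the filtration, with weights $r_1\leq\cdots\leq r_n$, and let $\bar e_j$ be the class of $e_j$ in $\gr^{r_j}M$. We set
$$\varphi(\bar e_j)=\sum_ia_{ij}e_i,\qquad A=(a_{ij})\in\GL_n(\F_p),\qquad \mu(t)={\rm diag}(t^{r_1},\ldots,t^{r_n}).$$

Let $K_\infty$ be obtained from $\Q_p$ by adjoining a compatible system of $p$-power roots of $-p$, and put $G_\infty=\Gal(\overline\Q_p/K_\infty)$. The theory of the field of norms \cite{Wi} identifies $G_\infty$ with the absolute Galois group $G_E$ of $E=\F_p((u))$. For a matrix $Y$ in characteristic $p$, we denote by $Y^{(p)}$ the matrix of the $p$-th powers of its entries.

Let $T$ be the contravariant Fontaine-Laffaille functor. We shall use the following known properties.

\medskip
(F1). The functor $T$ takes values in $\F_p$-representations of $G$. It is exact and fully faithful, it preserves dimensions, and its essential image is stable under subquotients. Let $V$ be crystalline with Hodge-Tate weights in $[0,r]$. Then the reduction of any stable lattice of $V$ lies in the essential image. Moreover, $D={\rm Hom}_G(V,B_{\rm cris})$ contains a lattice $\Lambda$ such that $\sum_ip^{-i}\varphi(\Lambda\cap\Fil^iD)=\Lambda$. The maps $p^{-i}\varphi$ make $\Lambda/p\Lambda$ a Fontaine-Laffaille module with the same weights as $V$, and $T(\Lambda/p\Lambda)$ is the reduction of a stable lattice of $V$ (cf. \cite{FL}).

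(F2). There is a natural isomorphism $T(M^\vee)\cong T(M)^\vee(r)$, compatible with biduality (cf. \cite{FL}).

(F3). The group $G^v$ acts trivially on $T(M)$ for $v>r/(p-1)$ (cf. \cite{Fo2}, \cite{Ab}).

(F4). As a representation of $G_\infty=G_E$, the space $T(M)$ is isomorphic to the space of row vectors $y\in(E^{\rm sep})^n$ such that
\begin{align}\label{eq}
y^{(p)}=y\,\mu(u)A
\end{align}
(cf. \cite{Wa}, \cite{Br}). As for any \'etale $\varphi$-module, an $\F_p$-basis of this space is a basis of $(E^{\rm sep})^n$.

\medskip
The goal of this section is the following improvement of (F3).

\begin{thm}\label{ram}
Assume that $2\leq r\leq p-2$. Let $M$ be a Fontaine-Laffaille module in which the weight $r$ has multiplicity one. Suppose that $T(M)$ carries a non-degenerate symmetric $G$-equivariant pairing with values in $\F_p(r)$. Then $G^v$ acts trivially on $T(M)$ for $v>(r-1)/(p-1)$.
\end{thm}

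\subsection{The bound over the field of norms}
Let $M$ be as in Theorem~\ref{ram}. By (F2) and full faithfulness, the pairing comes from a symmetric isomorphism $M\cong M^\vee$. This is a non-degenerate symmetric form $B$ on $M$ such that $(\Fil^iM)^\perp=\Fil^{r+1-i}M$, and such that $\varphi$ is an isometry for the induced form on $\gr M$.

Since $p$ is odd, a Witt decomposition along the filtration gives an adapted basis in which $B_{ij}:=B(e_i,e_j)$ vanishes unless $r_i+r_j=r$. We fix such a basis. Then
$${}^tA\,B\,A=B,\qquad \mu(t)B\mu(t)=t^rB.$$
The weights $0$ and $r$ have the same multiplicity. Hence $e_1$ is the only basis vector of weight $0$, and $e_n$ is the only one of weight $r$.

Let $F$ be a finite extension of $E$, with its valuation $w$ normalized by $w(u)=1$. The valuation of a matrix is the least valuation of its entries. For $b>0$, let $H_b$ be the group of similitudes $g\in\GL_n(F)$ of $B$ with $w(g-1)\geq b$. The formula
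$$\Psi(g)=\mu(u)A\,g^{(p)}A^{-1}\mu(u)^{-1}$$
defines a continuous endomorphism of the group of all similitudes of $B$ over $F$.

\begin{lem}\label{contract}
If $b>(r-1)/(p-1)$, then $\Psi(H_b)\subset H_{pb-(r-1)}$.
\end{lem}
\begin{proof}
Put $c=pb$. Since $r\geq2$, we have $c>1$. For $g\in H_b$, the matrix $g'=Ag^{(p)}A^{-1}$ belongs to $H_c$, and
$$\big(\Psi(g)-1\big)_{ij}=u^{r_i-r_j}(g'-1)_{ij}.$$
If $(i,j)\neq(1,n)$, then $r_j-r_i\leq r-1$, and this entry has valuation at least $c-(r-1)$.

To treat the remaining entry, note that $e_n$ is isotropic, and hence so is $g'e_n$. By the shape of $B$, this means that
$$2B_{1n}\,g'_{1n}g'_{nn}+\sum_{1<k,l<n}B_{kl}\,g'_{kn}g'_{ln}=0.$$
The element $2B_{1n}g'_{nn}$ is a unit, and every term of the sum has valuation at least $2c$. Therefore
$$w(u^{-r}g'_{1n})\geq2c-r\geq c-(r-1).$$
\end{proof}

We now recall Fontaine's criterion. A finite Galois extension $L/E$ has property $(P_m)$ if the following holds for every finite extension $F/E$: whenever there is a homomorphism of $\mathcal O_E$-algebras
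$$\mathcal O_L\to\mathcal O_F/\{x\mid w(x)\geq m\},$$
there is an $E$-embedding of $L$ in $F$. If $v_0\geq0$ and $(P_m)$ holds for all $m>1+v_0$, then $\Gal(L/E)^v$ is trivial for all $v>v_0$. This is \cite[Proposition 1.5]{Fo1} in the sharp form proved in \cite{Yo}. The numbering in these references differs from ours by $1$.

\begin{prop}\label{charp}
The group $G_E^v$ acts trivially on $T(M)$ for $v>(r-1)/(p-1)$.
\end{prop}
\begin{proof}
Let $L/E$ be the extension generated by the solutions of (\ref{eq}), and let $m>1+(r-1)/(p-1)$. We verify $(P_m)$.

Consider a homomorphism as in the definition of $(P_m)$, and write $\mathcal O_L=k_L[[t]]$. Its restriction to the finite field $k_L$ lifts to $\mathcal O_F$ by Hensel's lemma. The image of $t$ is nilpotent, so it lifts to the maximal ideal of $\mathcal O_F$. We thus obtain a lift to a continuous ring homomorphism $\eta:\mathcal O_L\to\mathcal O_F$. The element $u'=\eta(u)$ satisfies $w(u'-u)\geq m>1$. In particular $u'\neq0$, so $\eta$ is injective and extends to $L$.

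Let $Y\in\GL_n(L)$ be a matrix whose rows form a basis of the solutions of (\ref{eq}). Then $Y'=\eta(Y)$ lies in $\GL_n(F)$ and satisfies
$$Y'^{(p)}=Y'\mu(u')A=Y'h\,\mu(u)A,\qquad h:=\mu(u'/u)\in H_{m-1}.$$
Put $b_0=m-1$ and $b_{j+1}=pb_j-(r-1)$. Since $b_0>(r-1)/(p-1)$, this sequence increases to infinity. By Lemma~\ref{contract}, $\Psi^j(h)\in H_{b_j}$. Hence the product
$$g=h\,\Psi(h)\,\Psi^2(h)\cdots$$
converges in $H_{m-1}$, and $g=h\Psi(g)$. It follows that
$$(Y'g)^{(p)}=Y'h\,\mu(u)A\,g^{(p)}=Y'h\,\Psi(g)\,\mu(u)A=(Y'g)\,\mu(u)A.$$
So the rows of $Y'g$ are $n$ independent solutions of (\ref{eq}) with coordinates in $F$. Their $\F_p$-span consists of all the $p^n$ solutions, and therefore $L$ embeds in $F$ over $E$.
\end{proof}

\subsection{Return to $\Q_p$}
\begin{proof}(of Theorem~\ref{ram})
The extension $K_\infty/\Q_p$ is totally wildly ramified, and its smallest ramification break is $p/(p-1)>1$. Hence $G=G^1G_\infty$, and the Herbrand function of this extension is the identity on $[0,1]$. The compatibility of the field of norms with the ramification filtrations \cite[Section 3.3]{Wi} gives
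$$G^v\cap G_\infty=G_E^v\qquad\text{for}\quad0\leq v\leq1.$$
Let $(r-1)/(p-1)<v\leq1$. Since $G^1\subset G^v$, we obtain
$$G^v=G^1\cdot(G^v\cap G_\infty)=G^1\cdot G_E^v.$$
The first factor acts trivially by (F3), because $r<p-1$. The second acts trivially by Proposition~\ref{charp}. For $v>1$ we have $G^v\subset G^1$, which finishes the proof.
\end{proof}

\section{Crystalline representations unramified outside $7$}

\subsection{The residual representation}
From now on $p=7$ and $k=\Q(\zeta_7)$. The field $k$ has class number one, and $\lambda=(1-\zeta_7)$ is its only prime above $7$. We shall use the unconditional Odlyzko-Poitou inequality \cite{Po}: the root discriminant of a totally imaginary number field $F$ of degree $N$ satisfies
\begin{align}\label{Odl}
\log{\rm rd}(F)\geq\gamma+\log4\pi-6.860404\,N^{-2/3}.
\end{align}
Here $\gamma$ is Euler's constant, and $\gamma+\log4\pi>3.108$.

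\begin{lem}\label{field}
Let $F/\Q$ be a finite Galois extension which contains $k$ and is unramified at all primes different from $7$. Suppose that its ramification groups at $7$ are trivial for $v>1/2$. Then $[F:k]$ is $1$ or $7$.
\end{lem}
\begin{proof}
Suppose first that $F$ is tamely ramified. Then $\log{\rm rd}(F)<\log7<1.946$, and (\ref{Odl}) gives $[F:\Q]\leq14$. So $F/k$ has degree at most $2$, and it is abelian of conductor dividing $\lambda$. The ray class group modulo $\lambda$ is trivial, because the units $(1-\zeta_7^a)/(1-\zeta_7)$ represent all the classes in $\F_7^\times$. Hence $F=k$.

In general, let $\Gamma^v$ be the ramification groups of $F/\Q$ at a prime above $7$. The formula for the different reads
$$\log{\rm rd}(F)=\log7\cdot\int_{-1}^\infty\Big(1-\frac1{|\Gamma^v|}\Big)dv<\frac32\log7<2.919.$$
By (\ref{Odl}), $[F:\Q]\leq218$, so $[F:k]\leq36$. If this degree is prime to $7$, we are in the tame case. Otherwise it is $7a$ with $a\leq5$, and $\Gal(F/k)$ has a unique Sylow $7$-subgroup. Its fixed field is Galois over $\Q$ and tamely ramified, hence equal to $k$.
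\end{proof}

\begin{prop}\label{residual}
Let $V$ be as in Theorem~\ref{B}. Then the Jordan-H\"older factors of the reduction of $V$ modulo $7$ are powers of the cyclotomic character.
\end{prop}
\begin{proof}
We construct an $\F_7$-representation $W$ of $G_\Q$, unramified outside $7$, which has these Jordan-H\"older factors and on which $G^v$ acts trivially for $v>1/2$. In case (i), the reduction of any stable lattice will do, by (F1) and (F3) with $r=3$.

In case (ii), choose a stable lattice $U$ which is maximal among those on which the pairing takes values in $\Z_7(4)$. Let $U^\sharp\supset U$ be the dual lattice. If $7^jU^\sharp\subset U$ with $j\geq2$, then the pairing is still integral on $U+7^{j-1}U^\sharp$, so $7^{j-1}U^\sharp\subset U$ by maximality. Therefore $7U^\sharp\subset U$. Put
$$W=U/7U^\sharp\ \oplus\ U^\sharp/U.$$
The given pairing on the first summand, and $7$ times this pairing on the second, define a non-degenerate symmetric pairing $W\times W\to\F_7(4)$. The representation $W$ has the same Jordan-H\"older factors as $U^\sharp/7U^\sharp$. By (F1), its restriction to $G$ is $T(M)$ for a module $M$ with the same weights as $V$. Theorem~\ref{ram} with $r=4$ shows that $G^v$ acts trivially for $v>3/6$, as required.

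Now apply Lemma~\ref{field} to the compositum of $k$ and the splitting field of $W$. The group $\Gal(\overline\Q/k)$ acts on $W$ through a normal $7$-subgroup of the image of $G_\Q$, so it acts trivially on each Jordan-H\"older factor. These factors are thus irreducible $\F_7$-representations of $\Gal(k/\Q)=\F_7^\times$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Let $V'$ be an irreducible constituent of $V$. It is crystalline at $7$ with weights in $[0,4]$. By Proposition~\ref{residual}, the Jordan-H\"older factors of its reduction are powers of the cyclotomic character.

We first show that $V'$ is irreducible as a representation of $G$. Let $F_\infty$ be the compositum of $k$ and the splitting field of $V'$. Then $P=\Gal(F_\infty/k)$ is a pro-$7$ group. Let $I\subset\Gal(F_\infty/\Q)$ be an inertia group at $7$. If $I\cap P$ were a proper subgroup of $P$, it would lie in an open normal subgroup of index $7$ in $P$. This would give a cyclic extension of $k$ of degree $7$ which is unramified everywhere, and there is none. So $I\supset P$. Since $k/\Q$ is totally ramified at $7$, we get $I=\Gal(F_\infty/\Q)$, and the assertion follows.

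Next, let $D$ and $\Lambda$ be attached to $V'$ as in (F1), and let $a$ be the smallest weight of $V'$. Then $\Phi=7^{-a}\varphi$ preserves $\Lambda$. On $M=\Lambda/7\Lambda$ it induces the composite
$$M=\Fil^aM\longrightarrow\gr^aM\stackrel{\varphi}{\longrightarrow}M.$$
This composite is functorial for Fontaine-Laffaille modules whose weights are at least $a$. By (F1), $M$ has a composition series with one-dimensional quotients. At least one of them has weight $a$, and $\Phi$ is bijective on that quotient. Hence $\Phi$ is not nilpotent modulo $7$, and $\varphi$ has an eigenvalue of valuation $a$ on $D$.

Let $D'\neq0$ be the part of $D$ of slope $a$, with the induced filtration. Its Newton and Hodge numbers satisfy
$$t_N(D')=a\dim D'\leq t_H(D').$$
The weak admissibility of $D$ forces equality. So $D'$ is an admissible subobject of $D$, all of whose weights are equal to $a$. By irreducibility, $D'=D$. Thus $V'(-a)$ is crystalline with all weights zero, hence unramified at $7$. It is then unramified at every prime, and so it is trivial by Minkowski's theorem. This proves Theorem~\ref{B}. \qed

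\begin{cor}\label{geom}
Let $X$ be smooth and projective over $\Z$, of pure relative dimension $m$. Suppose that $H^m(X(\C),\Q)$ has Hodge level at most $3$, or that it has Hodge level $4$ and $h^{m/2+2,\,m/2-2}=1$. Then $h^{i,j}=0$ for $i+j=m$, $i\neq j$. If $m$ is even, $G_\Q$ acts trivially on $H^m_{\text{\rm \'et}}\big(X_{\overline\Q},\Q_7(m/2)\big)$.
\end{cor}
\begin{proof}
We may assume that $H=H^m_{\text{\rm \'et}}(X_{\overline\Q},\Q_7)$ is non-zero. It is unramified outside $7$ by smooth and proper base change. By \cite{Fa}, it is crystalline at $7$, and the weight $-i$ has multiplicity $h^{i,m-i}$.

Let $\ell$ be the level, so that $\ell\equiv m$ modulo $2$. The weights of $V=H\big((m+\ell)/2\big)$ lie in $[0,\ell]$. If $\ell=4$, then $m$ is even, and the cup product is a non-degenerate symmetric pairing $V\times V\to\Q_7(4)$. So Theorem~\ref{B} applies in both cases.

By the Weil conjectures, $H$ is pure of weight $m$. Hence $m$ is even and every constituent of $H$ is $\Q_7(-m/2)$. This gives the vanishing of the Hodge numbers. Finally, $H(m/2)$ is crystalline with all weights zero. It is therefore everywhere unramified, and hence trivial.
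\end{proof}

\section{Complete intersections over $\Z$}

\subsection{The statement}
A smooth complete intersection over $\Z$ of dimension $m$ and type $(d_1,\ldots,d_c)$ is a subscheme of $\PP^{m+c}_\Z$ defined by forms $f_1,\ldots,f_c$ of these degrees, which is smooth of relative dimension $m$. We assume that all $d_i\geq2$, and we set
$$d=\max_id_i,\qquad s=\sum_i(d_i-1).$$
The condition $s\geq2$ leaves out exactly the projective spaces and the quadrics.

\begin{thm}\label{main}
Let $m\geq1$ and $s\geq2$. There is no smooth complete intersection over $\Z$ of dimension $m$ and type $(d_1,\ldots,d_c)$ in any of the following cases.

(a). $m\leq3$.

(b). $m\geq4$ and $s+(\lfloor m/2\rfloor-2)d\leq m$.

(c). $m\geq4$ is even, $s+(m/2-2)d=m+1$, and either $m=4$ or only one of the $d_i$ is equal to $d$.
\end{thm}

Apart from two families of del Pezzo surfaces, case (a) is contained in (\ref{FA}). For $c$ quadrics, the inequality in (b) reads $c\leq4$ when $m$ is even and $c\leq5$ when $m$ is odd.

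We shall need two facts about the primitive Hodge numbers of the complex fibre. Put
$$\kappa=\max\Big(0,\Big\lceil\frac{m+1-s}{d}\Big\rceil\Big),\qquad\ell=m-2\kappa.$$
By \cite[Section 2]{De}, $h^{m-q,q}_{\rm prim}\neq0$ if and only if $\kappa\leq q\leq m-\kappa$. So $\ell$ is the Hodge level.

Secondly, $H^{m-q,q}_{\rm prim}$ is isomorphic to a graded piece of the Jacobian ring of $\sum_iy_if_i(x)$ (cf. \cite{Ko}). This piece is spanned by the monomials $x^\alpha y^\beta$ with
\begin{align}\label{jac}
|\beta|=q,\qquad|\alpha|=\sum_i\beta_id_i-(m+1-s).
\end{align}

\subsection{Hodge level zero}
\begin{prop}\label{zero}
There is no smooth complete intersection $X$ over $\Z$ with $m\geq1$, $s\geq2$ and $\ell\leq0$.
\end{prop}
\begin{proof}
The hypothesis means that $\kappa\geq m/2$. If $d\geq3$, then $\kappa\leq\lceil(m-1)/3\rceil$. This forces $m=2$ and then $s=2$, so $X$ is a cubic surface. If $d=2$, then $s=c$, and the inequality forces $c=2$ and $m$ even.

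Write $m=2e$, and let $b$ be the primitive middle Betti number. It is $6$ in the first case and $m+3$ in the second. By Corollary~\ref{geom} and the Lefschetz hyperplane theorem, the geometric Frobenius at $2$ acts on $H^{2i}$ as multiplication by $2^i$, and the odd cohomology vanishes. The Lefschetz trace formula gives
\begin{align}\label{count}
\#X(\F_2)=2^{m+1}-1+b\,2^e.
\end{align}
For a cubic surface this is $19$, whereas $\PP^3(\F_2)$ has only $15$ points.

Now let $X$ be the intersection of two quadrics, in $n=2e+3$ variables. For each of the three non-zero forms $Q$ of the pencil over $\F_2$, put
$$S(Q)=\sum_{x\in\F_2^n}(-1)^{Q(x)}.$$
Let $R$ be the radical of the polar form of $Q$. The restriction of $Q$ to $R$ is additive, and
$$S(Q)^2=2^n\sum_{z\in R}(-1)^{Q(z)}.$$
Hence $S(Q)=0$ unless $Q$ vanishes on $R$. In that case the quadric $Q=0$ is singular along $\PP(R)$. A line in $\PP(R)$ would meet another quadric of the pencil in a singular point of $X_{\overline\F_2}$, so $\dim R\leq1$. Thus $|S(Q)|\leq2^{e+2}$ in all cases. By orthogonality of characters,
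$$1+\#X(\F_2)=\frac14\Big(2^n+\sum_QS(Q)\Big)\leq2^{m+1}+3\cdot2^e.$$
Comparing with (\ref{count}), we get $m+3\leq3$, a contradiction.
\end{proof}

\subsection{Proof of the statement}
Let $X$ be a smooth complete intersection over $\Z$ as in Theorem~\ref{main}. By Proposition~\ref{zero}, we may assume that $\ell\geq1$. Then $h^{m-\kappa,\kappa}\neq0$ and $m-\kappa\neq\kappa$. To reach a contradiction, it is enough to check the hypothesis of Corollary~\ref{geom}.

In case (a), we have $\ell\leq m\leq3$. In case (b), we have $m+1-s>(\lfloor m/2\rfloor-2)d$. So $\kappa\geq\lfloor m/2\rfloor-1$, and again $\ell\leq3$.

In case (c), we have $\kappa=m/2-2$ and $m+1-s=\kappa d$. Hence $\ell=4$. For $q=\kappa$, the conditions (\ref{jac}) become
$$|\beta|=\kappa,\qquad|\alpha|=\sum_i\beta_i(d_i-d).$$
They force $\alpha=0$, and $\beta_i=0$ whenever $d_i<d$. If $\kappa=0$, or if the degree $d$ occurs only once, exactly one monomial is left. So $h^{m-\kappa,\kappa}=1$, and Theorem~\ref{main} is proved. \qed

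\begin{proof}(of Theorem~\ref{A})
For a hypersurface we have $s=d-1$. Case (a) covers $m\leq3$. The other dimensions are covered as follows:
$$\begin{array}{c|c|c}
d&\text{by (b)}&\text{by (c)}\\ \hline
3&m=4,5,6,7,8,9,11&m=10\\
4&m=4,5,7&m=6\\
5&m=4,5&\\
6&m=5&m=4
\end{array}$$
\end{proof}

\begin{rem}
The first hypersurfaces which we do not exclude have $(d,m)=(3,12)$, $(4,8)$, $(5,6)$, $(6,6)$, or $m=4$ and $d\geq7$. They have level $4$ and extreme Hodge number greater than one. The Lie algebra of the orthogonal group then contains a non-zero block joining the two extreme weights, so Lemma~\ref{contract} does not extend to them.
\end{rem}

\end{document}
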